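\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\rr{{\mathbb R}}
\def\rn{{{\mathbb R}^n}}
\def\cc{{\mathbb C}}
\def\zz{{\mathbb Z}}
\def\cn{{\mathbb N}}
\def\cm{{\mathcal M}}
\def\cl{{\mathcal L}}
\def\cs{{\mathcal S}}
\def\cx{{\mathcal X}}
\def\dv{\mathop{\rm div}\nolimits}
\def\re{\mathop{\rm Re}\nolimits}
\def\loc{{\rm loc}}
\def\ls{\lesssim}
\def\wz{\widetilde}
\def\ez{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Unbounded Solutions of Divergence Form Elliptic Equations
with Isotropic Complex Coefficients
\footnotetext{{\it Mathematics Subject Classification}. Primary 35J15;
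Secondary 35B65, 35B27, 42B35.
\endgraf{\it Key words and phrases.} complex conductivity, De Giorgi--Nash
theorem, $p$-ellipticity, laminate, heat semigroup, Hardy space, VMO.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}\small
\noindent{\bf Abstract.} Let $n\ge3$, $\theta\in(0,\pi)$ and
$p_\theta=n/[(n-2)\sin^2(\theta/4)]$, and let $a$ be a measurable scalar
function on $\rn$ such that $a$ and $1/a$ are bounded and
$|\arg a|\le\theta/2$. Weak solutions of $\dv(a\nabla u)=0$ are known to
lie in $L^p_\loc$ for $p<p_\theta$. In this paper, the exponent $p_\theta$
is shown to be optimal for every $\theta$, even among coefficients with
only two values. In fact, if $p>p_\theta$ and the quotient of the two
values has argument $\theta$ and large modulus, then, for a generic
arrangement of these values, the only local solutions in $L^p$ are the
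constants. A self-similar arrangement, polyhedral away from the origin,
also admits a solution outside $L^p_\loc$. In particular, the De
Giorgi--Nash theorem fails for isotropic coefficients of arbitrarily
small phase. Applications are given to heat semigroups, Green functions,
and the Hardy and VMO spaces associated with $-\dv(a\nabla)$.
\end{minipage}
\end{center}

\section{Introduction\label{s1}}

De Giorgi \cite{dg} and Nash \cite{n} proved that weak solutions of
\begin{equation}\label{1.1}
\dv(A\nabla u)=0
\end{equation}
are locally H\"older continuous if the matrix $A$ is real, bounded,
measurable and uniformly elliptic. For complex $A$, this remains true in
the plane. Auscher \cite{a96} showed that it also survives small complex
$L^\infty$ perturbations, the admissible size depending on both
ellipticity constants.

For general complex matrices, unbounded solutions were found by Maz'ya,
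Nazarov and Plamenevskii \cite{mnp} when $n\ge5$, and by Frehse \cite{f}
when $n\ge3$. Auscher, Coulhon and Tchamitchian \cite{act} deduced from the
first example that Gaussian heat kernel bounds can fail. Hofmann,
Mayboroda and McIntosh \cite{hmm} deduced from the second that
$2n/(n-2)$ is the best exponent of $L^p$ boundedness common to all the heat
semigroups. The matrices in these examples are anisotropic. For parabolic
counterexamples with time dependent coefficients, we refer to Mooney
\cite{mo} and to Auscher, Egert and Kosmala \cite{aek}.

Let now $n\ge3$ and $A=aI$, where $a$ is a scalar function such that $a$
and $1/a$ are bounded and $|\arg a|\le\theta/2$ for some
$\theta\in(0,\pi)$. Then \eqref{1.1} describes the electric potential in an
isotropic body carrying an alternating current. Set
\begin{equation}\label{1.2}
p_\theta\equiv\frac{n}{(n-2)\sin^2(\theta/4)}.
\end{equation}
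The theory of $p$-ellipticity, which goes back to Cialdea and Maz'ya
\cite{cm} and to Carbonaro and Dragi\v cevi\'c \cite{cd}, gives $L^p$
estimates for all $p\in[2,p_\theta)$. For solutions, this is due to
Dindo\v s and Pipher \cite{dp}; for the heat semigroup, see Egert \cite{e}
and ter Elst et al.\ \cite{ehrt}. Notice that $p_\theta$ is finite for every
$\theta>0$.

Two questions arise. Are the solutions in fact locally bounded, at least
when $\theta$ is small? If not, is $p_\theta$ the true exponent for isotropic
coefficients? The absence of De Giorgi--Nash estimates and of Green function
bounds for complex $a$ is a known obstacle in impedance tomography; see
Beretta and Francini \cite{bf}. The singularities at conical tips between
media of opposite signs \cite{hp,bcr} point to unbounded solutions when
$\theta$ is close to $\pi$, but they give no information for small $\theta$.
To our knowledge, the first question was open for small $\theta$, and the
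second for every $\theta$.

In this paper, we answer both questions, using coefficients with only two
values. Let $p>p_\theta$, and let the quotient of the two values have
argument $\theta$ and sufficiently large modulus. We prove that, for a
generic distribution of the two values in the sense of Baire, every local
solution which belongs to $L^p$ is constant. Thus such a medium has no
nonconstant continuous solution on any ball. We also construct a medium which
is invariant under $x\mapsto2x$, is polyhedral away from the origin, and has
a solution which is not in $L^p$ near the origin.

The proofs start from an explicit anisotropic matrix, which conducts mainly
along two families of spirals, with opposite phases. As in \cite{f}, it has
a homogeneous singular solution. We show that this matrix is obtained
exactly, by finitely many laminations, from two isotropic phases. We then
insert small copies of it at many points. Each copy forces one component of
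the gradient of an $L^p$ solution to vanish.

Several of these tools have a long history. The approximation of real
anisotropic media by isotropic ones is due to Marino and Spagnolo \cite{ms}.
Laminates were used by Faraco \cite{fa} and by Astala, Faraco and
Sz\'ekelyhidi \cite{afs} to obtain sharp gradient exponents for real
isotropic equations in the plane. The flexibility of composites of high
contrast is a theme of \cite{mc,cse}. For elliptic systems, nowhere
continuous solutions were constructed by John, Mal\'y and Star\'a \cite{jms}.

The remaining sections are arranged as follows. Section \ref{s2} contains the
known positive results and the facts on laminates that we use.

In Section \ref{s3}, we define the anisotropic matrix and show that it is a
laminate of the two phases; see Theorem \ref{t3.1} below.

In Section \ref{s4}, we prove the two main results, Theorems \ref{t4.1} and
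\ref{t4.2}. Their consequences for heat semigroups, Green functions, Riesz
transforms and Hardy and VMO spaces are collected in Corollary \ref{c4.1}.

We end this introduction by fixing some notation. Always $n\ge3$. For
$\xi,\eta\in\cc^n$, the product $\xi\cdot\eta\equiv\sum_j\xi_j\eta_j$ is
bilinear, and $\xi\otimes\eta$ is the matrix $(\xi_i\eta_j)$. We write
$X\ls Y$ if $X\le CY$ with $C$ independent of the quantities being varied.
For a ball $B$, the concentric ball with $t$ times its radius is $tB$, and
$u_B$ is the mean of $u$ on $B$. The symbol $H^1(U)$ denotes the Sobolev space
$W^{1,2}(U)$, and Hardy spaces are denoted by $\mathcal H^1$.

\section{Preliminaries\label{s2}}

In this section, we first recall the estimates which hold below $p_\theta$,
and then describe laminates and their convergence.

\subsection{Divergence form elliptic operators}

Let $\cm$ be the set of complex symmetric $n\times n$ matrices whose real part
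is positive definite. A {\it coefficient} is a measurable map $A$ from $\rn$
into a compact subset of $\cm$. It satisfies
$\re(A\xi\cdot\bar\xi)\ge\lambda|\xi|^2$ for some $\lambda>0$. A scalar
function $a$ is identified with $aI$. A {\it solution for $A$} in an open set
$U$ is a function $u\in H^1_\loc(U)$ such that
$\int A\nabla u\cdot\nabla\psi\,dx=0$ for all $\psi\in C_c^\infty(U)$. It
satisfies the Caccioppoli inequality
\begin{equation}\label{2.1}
\|\eta\nabla u\|_{L^2}\ls\|u\nabla\eta\|_{L^2}
\quad\mbox{for all real }\eta\in C_c^\infty(U).
\end{equation}

For $L\equiv-\dv(A\nabla)$ on $L^2(\rn)$, let $p_L$ and $\wz p_L$ be the
infimum and the supremum of those $q\in[1,\infty]$ for which
$\{e^{-tL}\}_{t>0}$ is uniformly bounded on $L^q(\rn)$. Since $A$ is
symmetric, $L^\ast f=\overline{L\bar f}$. Hence $p_L=p_{L^\ast}$ is the
conjugate exponent of $\wz p_L$.

Let $\mathcal H^1_L(\rn)$ be the Hardy space of Hofmann and Mayboroda
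\cite{hm}, let ${\rm VMO}_L(\rn)$ be the space of Jiang and Yang \cite{jy},
and let ${\rm CMO}(\rn)$ be the closure of $C_c(\rn)$ in ${\rm BMO}(\rn)$.
Parts (i)--(iii) of the next lemma can be found in \cite{a07}. Part (iv) is
contained in \cite[Proposition 4.2]{jy} and its proof.

\begin{lem}\label{l2.1}
{\rm (i)} There is $c>0$ such that, for all $t>0$, all closed sets $F_1,F_2$
at distance $d\ge0$, and all $g,G\in L^2$ supported in $F_1$,
$$\|e^{-tL}g\|_{L^2(F_2)}+t^{1/2}\|e^{-tL}\dv G\|_{L^2(F_2)}
\ls e^{-cd^2/t}(\|g\|_{L^2}+\|G\|_{L^2}).$$

{\rm (ii)} If $q\in(2,\wz p_L)$, then
$\|e^{-tL}\|_{L^2\to L^q}\ls t^{-\frac n2(\frac12-\frac1q)}$.

{\rm (iii)} If $r\in(1,p_L)$, then $\nabla L^{-1/2}$ is not bounded on
$L^r(\rn)$.

{\rm (iv)} If $\nabla(L^\ast)^{-1/2}$ is unbounded on $L^r(\rn)$ for some
$r\in(1,2)$, then the inclusions
$\mathcal H^1_{L^\ast}(\rn)\subset\mathcal H^1(\rn)$ and
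${\rm CMO}(\rn)\subset{\rm VMO}_L(\rn)$ are proper.
\end{lem}

The following is the positive result whose optimality is in question. Part (i)
is from \cite{dp}, and part (ii) from \cite{e}.

\begin{prop}\label{p2.1}
Let $\theta\in(0,\pi)$, and let $a$ be a scalar coefficient with
$|\arg a|\le\theta/2$. Then

{\rm (i)} every solution for $a$ belongs to $L^p_\loc$ for all $p<p_\theta$;

{\rm (ii)} $\wz p_L\ge p_\theta$ for $L=-\dv(a\nabla)$.
\end{prop}

\begin{proof}
We recall the short proof of (i), which explains \eqref{1.2}. Let
$\omega\equiv\theta/2$ and $2\le q<1/\sin^2(\omega/2)$. The upper bound on $q$
is equivalent to
\begin{equation}\label{2.2}
(q-2)\sin\omega<2\sqrt{q-1}\cos\omega.
\end{equation}
Let $u\in L^q_\loc$ be a solution and $w\equiv\min\{|u|,m\}$. Where $u\ne0$,
write $\bar u\nabla u/|u|=X+iY$ with $X,Y$ real. On $\{0<|u|<m\}$,
$$\nabla u\cdot\nabla(w^{q-2}\bar u)
=w^{q-2}\big[(q-1)|X|^2+|Y|^2+i(q-2)X\cdot Y\big],$$
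and almost everywhere else the left-hand side equals $w^{q-2}|\nabla u|^2$.
By \eqref{2.2},
$\re[a\nabla u\cdot\nabla(w^{q-2}\bar u)]\gtrsim w^{q-2}|\nabla u|^2$.
Testing the equation with $\eta^2w^{q-2}\bar u$, we obtain
$$\int\eta^2w^{q-2}|\nabla u|^2\,dx\ls\int|\nabla\eta|^2|u|^q\,dx.$$
Applying the Sobolev inequality to $\eta w^{(q-2)/2}u$ and letting
$m\to\infty$ gives $u\in L^{qn/(n-2)}_\loc$. Finitely many such steps,
starting from $q=2$, yield (i).
\end{proof}

\subsection{Laminates}

\begin{defn}\label{d2.1}
Let $M_1,M_2\in\cm$ have a common real unit eigenvector $\nu$, with
eigenvalues $m_1,m_2$, and let $t\in[0,1]$. By symmetry, both matrices
preserve $\nu^\perp\equiv\{\xi\in\cc^n:\xi\cdot\nu=0\}$. Their {\it laminate}
with normal $\nu$ and proportions $t,1-t$ is the matrix $M\in\cm$ given by
$$M\nu=\Big(\frac t{m_1}+\frac{1-t}{m_2}\Big)^{-1}\nu,\qquad
M=tM_1+(1-t)M_2\ \mbox{ on }\nu^\perp.$$
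The corresponding {\it layering of period $\ell$} is the coefficient which
equals $M_1$ where $x\cdot\nu/\ell\in(0,t)+\zz$, and $M_2$ elsewhere.

For $\alpha,\beta\in\cc$ with positive real parts, let
$\cl_0(\alpha,\beta)\equiv\{\alpha I,\beta I\}$, and let
$\cl_{j+1}(\alpha,\beta)$ consist of $\cl_j(\alpha,\beta)$ and all laminates of
two of its elements.
\end{defn}

We use the $H$-convergence of Murat and Tartar \cite{mt} in the following
form.

\begin{defn}\label{d2.2}
Coefficients $A_k$ {\it $H$-converge} to $A$ if all of them, together with $A$,
take values in one compact subset of $\cm$, and the following holds for every
bounded open set $O$. If $u_k\to u$ weakly in $H^1(O)$ and
$\dv(A_k\nabla u_k)\to h$ in $H^{-1}(O)$, then $\dv(A\nabla u)=h$.
\end{defn}

The next lemma is classical; see \cite{mt,mi}. We include the proof because
our matrices are complex.

\begin{lem}\label{l2.2}
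Let $A_k$ and $A$ take values in one compact subset of $\cm$. Then $A_k$
$H$-converges to $A$ in each of the following cases.

{\rm (i)} $A_k\to A$ almost everywhere.

{\rm (ii)} There are countably many disjoint open sets $O_i$ and numbers
$\ell_i>0$ such that $A_k=A$ outside $\bigcup_iO_i$ and, on each $O_i$, the
coefficient $A$ is a constant laminate and $A_k$ is the corresponding layering
of period $\ell_i/k$.
\end{lem}

\begin{proof}
Let $u_k,u,h,O$ be as in Definition \ref{d2.2}. In case (i),
$A_k\nabla\psi\to A\nabla\psi$ in $L^2$ for each test function $\psi$, and the
claim follows.

In case (ii), pass to a subsequence such that $A_k\nabla u_k\to F$ weakly in
$L^2(O)$. Then $\dv F=h$, and $F=A\nabla u$ outside $\bigcup_iO_i$. Fix $i$. On
$O_i$, write $A\nu=m\nu$ and $A_k(x)\nu=m_k(x\cdot\nu)\nu$. For
$\xi=\xi_0\nu+\xi'$ with $\xi'\in\nu^\perp$, set
$$w_k(x)\equiv\xi'\cdot x+\xi_0\int_0^{x\cdot\nu}\frac{m}{m_k(s)}\,ds,
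\qquad w(x)\equiv\xi\cdot x.$$
The functions $w_k$ are uniformly Lipschitz and tend to $w$ locally uniformly.
The field $A_k\nabla w_k=A_k\xi'+m\xi_0\nu$ is divergence free in $O_i$ and
tends weakly to $A\xi$.

Let $\varphi\in C_c^\infty(O\cap O_i)$. We test the equation of $u_k$ with
$\varphi w_k$, test that of $w_k$ with $\varphi u_k$, and subtract. Since $A_k$
is symmetric,
$$\int(w_kA_k\nabla u_k-u_kA_k\nabla w_k)\cdot\nabla\varphi\,dx
=-\langle\dv(A_k\nabla u_k),\varphi w_k\rangle.$$
By the Rellich theorem, we may let $k\to\infty$ and get
$$\int(wF-uA\xi)\cdot\nabla\varphi\,dx=\int F\cdot\nabla(\varphi w)\,dx.$$
This says that $\int\varphi\,(F-A\nabla u)\cdot\xi\,dx=0$. Hence $F=A\nabla u$
on $O\cap O_i$, which finishes the proof of Lemma \ref{l2.2}.
\end{proof}

\section{An anisotropic laminate of two isotropic phases\label{s3}}

In this section, we construct the coefficient which carries the singularity.
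From now on, we fix $\theta\in(0,\pi)$ and $p\in(p_\theta,\infty)$, and put
$\omega\equiv\theta/2$.

By \eqref{1.2}, there is $\gamma\in(0,\omega)$ with
$(n-2)\sin^2(\gamma/2)>n/p$. Let $c\equiv\frac{n-2}2\sin\gamma$ and, for
$\ez\ge0$,
$$b_2\equiv\ez+\cos\gamma,\qquad b_1\equiv c\sin\gamma,\qquad
b_0\equiv c^2\cos\gamma+(n-1)\ez,$$
\begin{equation}\label{3.1}
Q(s)\equiv b_2\,s(s+n-2)+b_1(2s+n-2)-b_0.
\end{equation}
Since $Q(1-n/2)<0$, the polynomial $Q$ has real roots $\sigma'<1-n/2<\sigma$.

Suppose that $\ez=0$ and $s=-\frac{n-2}2(1-\cos\gamma)$. Then
$s(s+n-2)=-c^2$ and $2s+n-2=(n-2)\cos\gamma$, so that
$Q(s)=(-1+2-1)c^2\cos\gamma=0$. Thus $\sigma=-(n-2)\sin^2(\gamma/2)$ when
$\ez=0$. We may therefore fix $\ez>0$ so small that
\begin{equation}\label{3.2}
\sigma'<1-\frac n2<\sigma<-\frac np.
\end{equation}

Let $Z$ be the finite set of vectors $\zeta=e+ie'$, where $e$ and $e'$ are
distinct vectors of the standard basis of $\rn$. It spans $\cc^n$. For
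$\zeta\in Z$ and $x\ne0$, define
$$V(x)\equiv\frac{(e\cdot x)e'-(e'\cdot x)e}{|x|},\qquad
P_\pm(x)\equiv\frac x{|x|}\pm cV(x),$$
\begin{equation}\label{3.3}
A_\zeta(x)\equiv\ez I+\frac{e^{i\gamma}}2P_-(x)\otimes P_-(x)
+\frac{e^{-i\gamma}}2P_+(x)\otimes P_+(x).
\end{equation}
This is a coefficient, homogeneous of degree $0$ and continuous away from the
origin. Below, $z^{\pm1/2}$ denote the principal values.

\begin{thm}\label{t3.1}
There is $K>1$, depending only on $n$, $\theta$ and $p$, with the following
property. If
\begin{equation}\label{3.4}
|z|>K\quad\mbox{and}\quad|\arg z-\theta|<1/K,
\end{equation}
then $\arg z\in(0,\pi)$ and
$A_\zeta(x)\in\cl_{3n+1}(z^{1/2},z^{-1/2})$ for all $\zeta\in Z$ and $x\ne0$.
\end{thm}

The main step towards Theorem \ref{t3.1} is the following lemma on diagonal
matrices. Let $\Sigma\equiv\{d\in\cc\setminus\{0\}:|\arg d|<\omega\}$.

\begin{lem}\label{l3.1}
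Let $\Gamma\subset\Sigma$ be compact. If $K$ is large enough and $z$ satisfies
\eqref{3.4}, then $\cl_{3n}(z^{1/2},z^{-1/2})$ contains every matrix which is
diagonal in a real orthonormal basis and has its eigenvalues in $\Gamma$.
\end{lem}

\begin{proof}
The sets $\cl_j$ are invariant under orthogonal changes of basis, so we work in
the standard basis $e_1,\dots,e_n$. Write
$$\alpha\equiv z^{1/2}=\kappa e^{i\omega'},\qquad
\beta\equiv z^{-1/2}=\kappa^{-1}e^{-i\omega'}.$$
The symbol $o(1)$ refers to the limit $\kappa\to\infty$, $\omega'\to\omega$.
Laminating ${\rm diag}(d_i)$ with a proportion $t$ of ${\rm diag}(h_i)$, with
normal $e_j$, has the effect
\begin{equation}\label{3.5}
\frac1{d_j}\mapsto\frac{1-t}{d_j}+\frac t{h_j},\qquad
d_i\mapsto(1-t)d_i+th_i\quad(i\ne j).
\end{equation}

We first produce a poor conductor whose phase is close to that of $\alpha$.
Start from $\beta I$, and laminate it successively with a proportion
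$t=\kappa^{-3/2}$ of $\alpha I$, with normals $e_1,\dots,e_n$. Initially
$\kappa^{1/2}d_i=o(1)$. By \eqref{3.5}, the $j$th step adds $e^{i\omega}+o(1)$ to
$\kappa^{1/2}d_i$ for $i\ne j$, and it divides $d_j$ by
$1-t+td_j/\alpha=1+o(1)$. We arrive at $H={\rm diag}(h_i)\in\cl_n(\alpha,\beta)$
with
\begin{equation}\label{3.6}
h_i=\kappa^{-1/2}\big[(n-1)e^{i\omega}+o(1)\big].
\end{equation}

Next, fix $N>0$ and let $v=(x_1,y_1,\dots,x_n,y_n)\in[0,N]^{2n}$. Start from
$\alpha I$. For $j=1,\dots,n$ in turn, laminate with normal $e_j$, first with a
proportion $x_j/\kappa$ of $\beta I$, and then with a proportion
$(n-1)y_j\kappa^{-1/2}$ of $H$. For large $\kappa$, these proportions lie in
$[0,1]$, and the resulting matrix belongs to $\cl_{3n}(\alpha,\beta)$.

We follow the reciprocals $r_i\equiv1/d_i$, which are initially $o(1)$. By
\eqref{3.5} and \eqref{3.6}, the two laminations with normal $e_j$ add
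$x_je^{i\omega}+y_je^{-i\omega}+o(1)$ to $r_j$. For $i\ne j$, each of them
replaces $r_i$ by $r_i/(1-t+thr_i)$, where $t=o(1)$ and $h\in\{\beta,h_i\}$ is
$o(1)$; thus it changes $r_i$ by $o(1)$. Hence the final vector
$R_z(v)\equiv(r_1,\dots,r_n)$, which is continuous in $v$, converges uniformly
on $[0,N]^{2n}$ to
$$R(v)\equiv\big(x_je^{i\omega}+y_je^{-i\omega}\big)_{j=1}^n.$$

The map $R:\rr^{2n}\to\cc^n$ is a real linear isomorphism which sends
$(0,\infty)^{2n}$ onto $\Sigma^n$. Since $\Gamma$ is compact, there are
$N,\eta>0$ such that
$$w\equiv R^{-1}(1/d_1,\dots,1/d_n)\in[\eta,N-\eta]^{2n}
\quad\mbox{for all }d_1,\dots,d_n\in\Gamma.$$
If $K$ is large, then every coordinate of $v-R^{-1}R_z(v)$ is at most $\eta$ in
modulus. So $v\mapsto w+v-R^{-1}R_z(v)$ maps $[0,N]^{2n}$ into itself. By the
Brouwer theorem, it has a fixed point $v$, and then
$R_z(v)=(1/d_1,\dots,1/d_n)$. This proves Lemma \ref{l3.1}.
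\end{proof}

\begin{proof}[Proof of Theorem \ref{t3.1}]
Fix $\zeta$ and $x$. As $n\ge3$, there is a real unit vector $\nu$ orthogonal to
both $x$ and $V(x)$. Set
$$M_\pm\equiv e^{\pm i\gamma}\Big[P_\mp\otimes P_\mp
+\frac{\ez}{\cos\gamma}(I-\nu\otimes\nu)+\ez\cos\gamma\ \nu\otimes\nu\Big].$$
The matrix in brackets is real and symmetric, with eigenvalues in the interval
$J\equiv[\ez\cos\gamma,\,1+c^2+\ez/\cos\gamma]$. Since $\gamma<\omega$, the set
$\Gamma\equiv e^{i\gamma}J\cup e^{-i\gamma}J$ is a compact subset of $\Sigma$,
independent of $\zeta$ and $x$. By Lemma \ref{l3.1},
$M_\pm\in\cl_{3n}(z^{1/2},z^{-1/2})$ when $K$ is large.

On $\nu^\perp$, we have $\frac12(M_++M_-)=A_\zeta(x)$. Also,
$M_\pm\nu=\ez e^{\pm i\gamma}\cos\gamma\,\nu$, and the harmonic mean of these two
eigenvalues is $\ez$, while $A_\zeta(x)\nu=\ez\nu$. Thus $A_\zeta(x)$ is the
laminate of $M_+$ and $M_-$ with normal $\nu$ and equal proportions. The proof of
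Theorem \ref{t3.1} is complete.
\end{proof}

We now describe the solutions for $A_\zeta$. Let $Y$ be the function
$x'\mapsto\zeta\cdot x'$ on the unit sphere $S^{n-1}$, normalized in
$L^2(S^{n-1})$ by a positive factor.

\begin{prop}\label{p3.1}
{\rm (i)} The function $|x|^\sigma Y(x/|x|)$ is a solution for $A_\zeta$ in
$\rn\setminus\{0\}$.

{\rm (ii)} Let $0<\delta<\rho$, and let $A$ be a coefficient which equals
$A_\zeta$ on $B(0,\delta)$ and a constant scalar $a_0$ on
$B(0,\rho)\setminus B(0,\delta)$. If $u\in L^p(B(0,\rho))$ is a solution for $A$
in $B(0,\rho)$, then
$$\int_{B(0,\rho)}u(x)\,\bar\zeta\cdot x\,dx=0.$$
\end{prop}

\begin{proof}
Write $r=|x|$. The operator $T\equiv rV\cdot\nabla$ generates a rotation. It is
skew-symmetric on each sphere, and $TY=iY$. Moreover, $Y$ is an eigenfunction of
the spherical Laplacian with eigenvalue $-(n-1)$. Given $u$ and $\psi$, let
$$f(r)\equiv\int_{S^{n-1}}u(rx')\overline{Y(x')}\,dx',\qquad
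g(r)\equiv\int_{S^{n-1}}\psi(rx')Y(x')\,dx'.$$
Suppose that $u=fY$ or that $\psi=g\overline Y$. Since
$P_\pm\cdot\nabla=\partial_r\pm cT/r$, we have, for almost every $r$,
$$\int_{S^{n-1}}(P_\pm\cdot\nabla u)(P_\pm\cdot\nabla\psi)\,dx'
=\Big(f'\pm\frac{icf}r\Big)\Big(g'\mp\frac{icg}r\Big),$$
$$\int_{S^{n-1}}\nabla u\cdot\nabla\psi\,dx'=f'g'+(n-1)\frac{fg}{r^2}.$$
By \eqref{3.3}, it follows that
\begin{equation}\label{3.7}
\int_{S^{n-1}}A_\zeta\nabla u\cdot\nabla\psi\,dx'
=b_2f'g'+\frac{b_1}r(fg'-f'g)+\frac{b_0}{r^2}fg.
\end{equation}
The integral of \eqref{3.7} against $r^{n-1}\,dr$ vanishes for all test
functions $g$ exactly when
\begin{equation}\label{3.8}
F=b_2f'+\frac{b_1}rf\quad\mbox{satisfies}\quad
(r^{n-1}F)'=r^{n-1}\Big(\frac{b_0}{r^2}f-\frac{b_1}rf'\Big).
\end{equation}
For $f=r^s$, this is the equation $Q(s)=0$; see \eqref{3.1}. This proves (i).

For (ii), we test the equation of $u$ with $g\overline Y$, where
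$g\in C_c^\infty(0,\rho)$. We find that $f\in H^1_\loc(0,\rho)$ satisfies
\eqref{3.8} in the sense of distributions on $(0,\rho)$, where, for $r>\delta$,
the triple $(b_2,b_1,b_0)$ is replaced by $(a_0,0,(n-1)a_0)$. Thus $(f,F)$ is
locally absolutely continuous and solves a linear first order system with
locally bounded coefficients on $(0,\rho)$.

On $(0,\delta)$, we have $f=c_1r^\sigma+c_2r^{\sigma'}$. By the H\"older
inequality, $\int_0^\delta|f|^pr^{n-1}\,dr<\infty$, and so \eqref{3.2} forces
$c_1=c_2=0$. By uniqueness for the first order system, $f=0$ on all of
$(0,\rho)$. Integrating $r^nf(r)$ over $(0,\rho)$ gives (ii).
\end{proof}

\section{Solutions for two-valued coefficients\label{s4}}

In this section, we prove the main results. Let $K$ be as in Theorem \ref{t3.1},
fix $z$ satisfying \eqref{3.4}, and write $\cl_j\equiv\cl_j(z^{1/2},z^{-1/2})$.
For a measurable set $E\subset\rn$, let
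$$a_E\equiv z^{1/2}\chi_E+z^{-1/2}\chi_{\rn\setminus E}.$$
If $\arg z=\theta$, then $|\arg a_E|=\theta/2$. Let $\cx$ be the space of
measurable subsets of $\rn$, modulo null sets, with the complete metric
$d(E,E')\equiv\int_{E\triangle E'}e^{-|x|}\,dx$.

\begin{thm}\label{t4.1}
Let $n\ge3$, $\theta\in(0,\pi)$ and $p\in(p_\theta,\infty)$, and let $z$ satisfy
\eqref{3.4}. Then all $E$ in a dense $G_\delta$ subset of $\cx$ have the
following property. If $U\subset\rn$ is open and connected, and
$u\in L^p_\loc(U)$ is a weak solution of $\dv(a_E\nabla u)=0$ in $U$, then $u$
is constant.
\end{thm}

The proof of Theorem \ref{t4.1} uses a compactness property. For a ball $B$,
$m\in\cn$ and a coefficient $A$, let $W(A;B,m)$ be the set of solutions $u$ for
$A$ in $2B$ such that
$$\|u\|_{L^p(2B)}\le m\quad\mbox{and}\quad\|u-u_B\|_{L^2(B)}\ge1.$$

\begin{lem}\label{l4.1}
If $A_k$ $H$-converges to $A$ and $u_k\in W(A_k;B,m)$, then a subsequence of
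$\{u_k\}$ converges in $L^2_\loc(2B)$ to an element of $W(A;B,m)$.
\end{lem}

\begin{proof}
Since $p>2$, the sequence is bounded in $H^1_\loc(2B)$ by \eqref{2.1}. A
subsequence converges weakly in this space, strongly in $L^2_\loc(2B)$ and almost
everywhere. The limit is a solution for $A$ by Definition \ref{d2.2}. It
satisfies the first inequality by the Fatou lemma, and the second by the strong
convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
Let $\mathcal F(B,m)\equiv\{E\in\cx:W(a_E;B,m)\ne\emptyset\}$. By Lemmas
\ref{l2.2}(i) and \ref{l4.1}, this set is closed. We claim that its interior is
empty.

Assume the claim for the moment. By the Baire theorem, the complement of the
union of the sets $\mathcal F(B,m)$, over all $m\in\cn$ and all balls $B$ with
rational center and radius, is a dense $G_\delta$ set. Let $E$ belong to it, and
let $u$ and $U$ be as in the theorem. Let $B$ be a rational ball with
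$\overline{2B}\subset U$. If $u$ were not constant on $B$, a multiple of $u$
would belong to some $W(a_E;B,m)$. Hence $u$ is locally constant, and so
constant.

To prove the claim, suppose that $\mathcal F(B,m)$ has an interior point $E_0$.
We may take $E_0$ to be a finite union of dyadic cubes, because such sets are
dense in $\cx$. Choose $\tau>0$ such that $E\in\mathcal F(B,m)$ whenever
$|E\triangle E_0|<\tau$. We reach a contradiction in three steps.

{\it Step 1.} Let $G$ be a bounded open set with $|G|<\tau$. Denote by $\cs_j$
the class of coefficients which equal $a_{E_0}$ outside $G$ and for which $G$
is, up to a null set, a finite union of disjoint open sets, on each of which the
coefficient is a constant from $\cl_j$. We show that
\begin{equation}\label{4.1}
W(A;B,m)\ne\emptyset\quad\mbox{for all }A\in\cs_j\mbox{ and all }j\ge0.
\end{equation}
For $j=0$, this holds by the choice of $\tau$. Let $A\in\cs_{j+1}$. On each piece
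where the value of $A$ is not in $\cl_j$, replace it by the corresponding
layering of period $1/k$. The resulting coefficients belong to $\cs_j$, and they
$H$-converge to $A$ by Lemma \ref{l2.2}(ii). Lemma \ref{l4.1} now gives
\eqref{4.1} by induction.

{\it Step 2.} There is an open set $O\subset B$ with $|B\setminus O|=0$ on which
$a_{E_0}$ is locally constant. Solutions for $a_{E_0}$ are harmonic in $O$.
Choose distinct points $y_1,y_2,\ldots\in O$ and vectors
$\zeta_1,\zeta_2,\ldots\in Z$ such that $\{y_j:\zeta_j=\zeta\}$ is dense in $O$
for each $\zeta\in Z$. We show that, for each $J\in\cn$, there is
$u_J\in W(a_{E_0};B,m)$ with
\begin{equation}\label{4.2}
\bar\zeta_j\cdot\nabla u_J(y_j)=0\quad\mbox{for }j=1,\dots,J.
\end{equation}

Take $\rho>0$ such that the balls $B(y_j,\rho)$, $j\le J$, are disjoint and
contained in $O$. Let $\delta\in(0,\rho)$ be so small that
$G\equiv\bigcup_{j\le J}B(y_j,\delta)$ has measure less than $\tau$. Define
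$$A^\delta(x)\equiv
\begin{cases}A_{\zeta_j}(x-y_j),&x\in B(y_j,\delta),\ j\le J,\\
a_{E_0}(x)I,&x\notin G.\end{cases}$$
Cut each ball $B(y_j,\delta)$ by a fine grid of cubes, and replace $A^\delta$ on
each piece by its value at one point of the piece other than $y_j$. By Theorem
\ref{t3.1}, this gives coefficients in $\cs_{3n+1}$. They converge to $A^\delta$
almost everywhere as the mesh tends to $0$. By \eqref{4.1} and Lemmas
\ref{l2.2}(i) and \ref{l4.1}, there is $u^\delta\in W(A^\delta;B,m)$. Proposition
\ref{p3.1}(ii) yields
\begin{equation}\label{4.3}
\int_{B(y_j,\rho)}u^\delta(x)\,\bar\zeta_j\cdot(x-y_j)\,dx=0
\quad\mbox{for }j=1,\dots,J.
\end{equation}

As $\delta\to0$, the coefficients $A^\delta$ stay in one compact subset of $\cm$
and tend to $a_{E_0}$ almost everywhere. By Lemmas \ref{l2.2}(i) and \ref{l4.1},
a subsequence of $u^\delta$ converges in $L^2(B)$ to some
$u_J\in W(a_{E_0};B,m)$, which also satisfies \eqref{4.3}. Since $u_J$ is
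harmonic in $B(y_j,\rho)$, the orthogonality of spherical harmonics shows that
its integral in \eqref{4.3} is a positive multiple of
$\bar\zeta_j\cdot\nabla u_J(y_j)$. Thus \eqref{4.2} holds.

{\it Step 3.} By Lemma \ref{l4.1} once more, a subsequence of $\{u_J\}$ converges
in $L^2(B)$ to some $u\in W(a_{E_0};B,m)$. By harmonicity, the gradients converge
at every point of $O$. Hence $\bar\zeta_j\cdot\nabla u(y_j)=0$ for all $j$. By
density, $\bar\zeta\cdot\nabla u=0$ in $O$ for every $\zeta\in Z$. Since $Z$ spans
$\cc^n$, we get $\nabla u=0$ almost everywhere in $B$. This contradicts
$\|u-u_B\|_{L^2(B)}\ge1$, and finishes the proof of Theorem \ref{t4.1}.
\end{proof}

We next show that a singular solution already exists in a medium with a simple
geometry. Let $D\equiv\{x\in\rn:1<\max_j|x_j|<2\}$.

\begin{thm}\label{t4.2}
Under the assumptions of Theorem \ref{t4.1}, there are a set $E\subset\rn$, a
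number $s\in\cc$ with $1-n/2<\re s<-n/p$, and a nonzero weak solution $u$ of
$\dv(a_E\nabla u)=0$ in $\rn$ such that

{\rm (i)} $2E=E$, and $E\cap D$ is a finite union of convex polyhedra;

{\rm (ii)} $u(2x)=2^su(x)$, and hence $u\notin L^p(B(0,r))$ for every $r>0$.
\end{thm}

For the proof of Theorem \ref{t4.2}, we use Floquet theory (see \cite{ku}) for
the dilation $x\mapsto2x$. Call a coefficient {\it periodic} if $A(2x)=A(x)$.
Call $s\in\cc$ an {\it exponent} of such a coefficient if it has a nonzero
solution in $\rn\setminus\{0\}$ with $u(2x)=2^su(x)$.

\begin{lem}\label{l4.2}
Let periodic coefficients $A_k$ $H$-converge to a periodic coefficient $A$, and
let $s_0$ be an exponent of $A$. Then each neighborhood of $s_0$ contains an
exponent of $A_k$ for all large $k$.
\end{lem}

\begin{proof}
Let $\mathcal W$ be the space of all $v\in H^1_\loc(\rn\setminus\{0\})$ with
$v(2x)=v(x)$, normed by $\|v\|_{H^1(D)}$. Define
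$T_A(s):\mathcal W\to\mathcal W'$ by
$$\langle T_A(s)v,\varphi\rangle\equiv
\int_DA\nabla(|x|^sv)\cdot\nabla(|x|^{2-n-s}\varphi)\,dx.$$
It is a polynomial in $s$. For $\psi\in H^1$ with compact support in
$\rn\setminus\{0\}$, let
$\Pi_s\psi(x)\equiv\sum_{j\in\zz}|2^jx|^{n-2+s}\psi(2^jx)$. Splitting $\rn$ into
the sets $2^jD$ and rescaling, we obtain
\begin{equation}\label{4.4}
\int_\rn A\nabla(|x|^sv)\cdot\nabla\psi\,dx=\langle T_A(s)v,\Pi_s\psi\rangle.
\end{equation}
For each open set $O$ with compact closure in $\rn\setminus\{0\}$, the map
$\Pi_s:H_0^1(O)\to\mathcal W$ is bounded, locally uniformly in $s$. A dyadic
partition of unity shows that it is onto if $O$ is a large annulus. Thus $s$ is
an exponent exactly when $T_A(s)$ is not injective.

Taking $\varphi=\bar v$, we get the G\aa rding inequality
\begin{equation}\label{4.5}
\|v\|_{\mathcal W}^2\le C\re\langle T_A(s)v,\bar v\rangle+C\|v\|_{L^2(D)}^2.
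\end{equation}
It holds also for $A_k$, with $C$ independent of $k$ and of $s$ in a bounded set.
Therefore $T_A(s)$ and $T_{A_k}(s)$ are Fredholm operators of index $0$.

If $\re s=1-n/2$, then $|x|^{2-n-s}\bar v$ is the conjugate of $|x|^sv$. In this
case, $T_A(s)v=0$ implies that $|x|^sv$ is constant, and hence that $v=0$, since
$|2^s|\ne1$. By the analytic Fredholm theorem, the exponents of $A$ form a
discrete set. Inside the given neighborhood, choose a closed disc $\Delta$
centered at $s_0$ whose boundary contains no exponent of $A$.

We claim that
\begin{equation}\label{4.6}
\|v\|_{\mathcal W}\ls\|T_{A_k}(s)v\|_{\mathcal W'}
\quad\mbox{for }s\in\partial\Delta\mbox{ and large }k.
\end{equation}
Otherwise, along a subsequence, there are $s_k\to s$ on $\partial\Delta$ and unit
vectors $v_k$, tending weakly to some $v$, such that $T_{A_k}(s_k)v_k\to0$. By
\eqref{4.5} and the Rellich theorem, $v\ne0$. By \eqref{4.4} and Definition
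\ref{d2.2}, $|x|^sv$ is a solution for $A$ in $\rn\setminus\{0\}$. This contradicts
the choice of $\Delta$.

Suppose now that infinitely many $A_k$ have no exponent in $\Delta$. For these
$k$, the function $T_{A_k}(s)^{-1}$ is holomorphic near $\Delta$. By \eqref{4.6}
and the maximum principle, the operators $T_{A_k}(s_0)^{-1}$ are uniformly
bounded. Given $h\in\mathcal W'$, let $v$ be a weak limit point of
$T_{A_k}(s_0)^{-1}h$. Then $T_A(s_0)v=h$, again by \eqref{4.4} and Definition
\ref{d2.2}. So $T_A(s_0)$ is onto, and hence injective. This is impossible
because $s_0$ is an exponent, and Lemma \ref{l4.2} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.2}]
Let $S\equiv\{s\in\cc:1-n/2<\re s<-n/p\}$, and fix $\zeta\in Z$. By Proposition
\ref{p3.1}(i) and \eqref{3.2}, $A_\zeta$ has an exponent in $S$. Denote by
$\mathcal P_j$ the class of periodic coefficients for which $D$ is, up to a null
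set, a finite union of disjoint open convex polyhedra, on each of which the
coefficient is a constant from $\cl_j$.

Divide $D$ into dyadic cubes of side $2^{-k}$, replace $A_\zeta$ on each cube by
its value at the center, and extend periodically. By Theorem \ref{t3.1} and
Lemmas \ref{l2.2}(i) and \ref{l4.2}, for large $k$ we obtain a member of
$\mathcal P_{3n+1}$ with an exponent in $S$.

Suppose that $A\in\mathcal P_{j+1}$ has an exponent in $S$. On each polyhedron in
$D$ where its value is not in $\cl_j$, replace it by the corresponding layering
of period $1/k$, and extend periodically. The new coefficient belongs to
$\mathcal P_j$. By Lemmas \ref{l2.2}(ii) and \ref{l4.2}, it has an exponent in $S$
when $k$ is large. After $3n+1$ such steps, we reach a coefficient $a_E$, with $E$
as in (i), which has an exponent $s\in S$.

Let $u$ be a corresponding solution in $\rn\setminus\{0\}$. By scaling, there are
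constants $C_1\in(0,\infty)$ and $C_2\in(0,\infty]$ such that, for all $j\in\zz$,
$$\int_{2^{-j}D}\Big(|\nabla u|^2+\frac{|u|^2}{|x|^2}\Big)dx
=C_12^{-j(2\re s+n-2)},\quad
\int_{2^{-j}D}|u|^p\,dx=C_22^{-j(p\re s+n)}.$$
The first sequence is summable over $j\ge0$. Cutting $u$ off near the origin and
passing to the limit, we see that $u\in H^1_\loc(\rn)$. Since $n\ge3$, each test
function is a limit in $H^1$ of test functions vanishing near the origin. Hence
$u$ is a solution in all of $\rn$. The second sequence is not summable over
$j\ge0$, which gives (ii) and finishes the proof of Theorem \ref{t4.2}.
\end{proof}

We conclude with the consequences for the associated operators.

\begin{cor}\label{c4.1}
Let $E$ be as in Theorem \ref{t4.1} or Theorem \ref{t4.2}, and let
$L\equiv-\dv(a_E\nabla)$.

{\rm (i)} We have $\wz p_L\le p$. In particular, $e^{-tL}$ has no Gaussian upper
bound. Consequently, the infimum of $\wz p_L$ over all scalar coefficients $a$
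with $|\arg a|\le\theta/2$ is exactly $p_\theta$.

{\rm (ii)} The solution operator of the Dirichlet problem for $L$ in
$\Omega\equiv B(0,1)$ is not given by a kernel satisfying
$|\mathcal G(x,y)|\ls|x-y|^{2-n}$.

{\rm (iii)} The Riesz transform $\nabla L^{-1/2}$ is unbounded on $L^r(\rn)$ for
$1<r<p/(p-1)$. Moreover, $\mathcal H^1_L(\rn)\subsetneqq\mathcal H^1(\rn)$ and
${\rm CMO}(\rn)\subsetneqq{\rm VMO}_L(\rn)$.
\end{cor}

\begin{proof}
In both cases, there is a solution $u$ in $\Omega$ which is not in
$L^p_\loc(\Omega)$. For Theorem \ref{t4.1}, take the Lax--Milgram solution with
boundary values $x_1$. Choose a ball $B$ with $4B\subset\Omega$ and
$u\notin L^p(B)$, and choose $\eta\in C_c^\infty(3B)$ with $\eta=1$ on $2B$. Then
$v\equiv\eta u\in H^1(\rn)$ satisfies
\begin{equation}\label{4.7}
Lv=g+\dv G,\qquad g\equiv-a_E\nabla u\cdot\nabla\eta,\quad
G\equiv-a_Eu\nabla\eta,
\end{equation}
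where $g,G\in L^2$ are supported in $3B\setminus2B$.

To prove (i), we adapt the truncation argument of \cite{hmm}. Suppose that
$p<q<\wz p_L$, and let $h_t\equiv e^{-tL}(g+\dv G)$. By \eqref{4.7},
$$v=e^{-L}v+\int_0^1h_t\,dt.$$
By Lemma \ref{l2.1}(i) and (ii), we have $e^{-L}v\in L^q(\rn)$ and, for
$t\in(0,1)$,
$$\|h_t\|_{L^2(B)}\ls t^{-1/2}e^{-c_B/t},\qquad\|h_t\|_{L^q}\ls t^{-1/2-n/4},$$
where $c_B>0$. By the H\"older inequality, $\|h_t\|_{L^p(B)}$ is bounded on
$(0,1)$. Thus $v\in L^p(B)$, a contradiction. The statement on the infimum follows
by taking $\arg z=\theta$, letting $p$ decrease to $p_\theta$, and using
Proposition \ref{p2.1}(ii).

For (ii), suppose that such a kernel exists. Let $\varphi\in L^\infty$ be
supported in $B$, and let $w\in H^1_0(\Omega)$ solve $Lw=\varphi$. Then
$|w|\ls\|\varphi\|_{L^1}$ on $4B\setminus\frac32B$. By \eqref{2.1}, also
$\|\nabla w\|_{L^2(3B\setminus2B)}\ls\|\varphi\|_{L^1}$. From \eqref{4.7}, we get
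$$\Big|\int_Bu\varphi\,dx\Big|=\Big|\int_\Omega a_E\nabla v\cdot\nabla w\,dx\Big|
=\Big|\int_\Omega(gw-G\cdot\nabla w)\,dx\Big|\ls\|\varphi\|_{L^1}.$$
Hence $u\in L^\infty(B)$, which is again a contradiction.

Finally, (i) gives $p_L=p_{L^\ast}\ge p/(p-1)$. So (iii) follows from Lemma
\ref{l2.1}(iii) and (iv), applied to $L$ and to $L^\ast$.
\end{proof}

\begin{rem}\label{r4.1}
(i) The imaginary part of the coefficient can be taken to be an arbitrarily small
constant. Indeed, let $\delta>0$ and $z\equiv(\Lambda-i\delta)/(1-i\delta)$. As
$\Lambda\to\infty$, we have $|z|\to\infty$ and $\arg z\to\arctan\delta$. We apply
Theorem \ref{t4.1} with $\theta=\arctan\delta$, multiply the equation by a
constant, and take complex conjugates. It follows that, for large $\Lambda$, there
is a measurable function $b:\rn\to\{1,\Lambda\}$ such that
$$\dv((b+i\delta)\nabla u)=0$$
has no nonconstant locally bounded solution on any ball. Thus the size of the
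perturbation in \cite{a96} must depend on the upper bound of the real
coefficient, even for isotropic equations.

(ii) By Proposition \ref{p2.1}, neither Theorem \ref{t4.1} nor Theorem \ref{t4.2}
holds for $p<p_\theta$. We do not decide what happens at $p=p_\theta$. Nor do we
determine the best exponent when the contrast $|z|$ is fixed, since our constant
$K$ depends on $p$.
\end{rem}

\end{document}
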